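# Almost Global Stability of Lane–Emden Stars for the Free Boundary Problem of the 3-D Compressible Euler–Poisson Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spherically symmetric motions of an inviscid self-gravitating gas with a physical vacuum boundary. For almost every adiabatic exponent $\gamma>4/3$, we prove that the Lane–Emden star is almost globally stable in the class of classical solutions. For every $M$, a sufficiently regular perturbation of small size $\epsilon$ gives a classical solution for $|t|\le\epsilon^{-M}$. On this interval the solution stays $\epsilon^{1-1/M}$-close to the star in a high order norm, no shock forms, and the physical vacuum condition persists. The same holds for the non-isentropic monatomic gas near polytropes of almost every index.

## 1. Introduction

### 1.1 Background and motivations

A gaseous star occupying a moving domain $\mathscr D_t\subset\mathbb R^3$ obeys
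$$
\begin{aligned}
&D_t\rho+\rho\,\mathrm{div}\,v=0,\qquad \rho D_tv+\nabla p=\rho\nabla\phi,\qquad D_ts=0&&\text{in }\mathscr D_t,\\
&p=0,\qquad v\cdot N=\mathscr V(\partial\mathscr D_t)&&\text{on }\partial\mathscr D_t,\\
&-\Delta\phi=\rho\,1_{\mathscr D_t}\ \text{ in }\mathbb R^3,\qquad \phi\to0\ \text{ at infinity}.
\end{aligned}\tag{1.1}
$$
Here $\rho,v,s$ are the density, velocity and entropy, $p=e^s\rho^\gamma$, and $D_t=\partial_t+v\cdot\nabla$. The outer normal is $N$, and $\mathscr V$ is the normal speed of the boundary.

For $0<\alpha<5$, let $w(r)$ solve $w''+2w'/r=-w^\alpha$, $w(0)=1$, $w'(0)=0$, and let $R$ be its first zero. The *polytrope of index $\alpha$* is the static solution
$$\bar\rho=w^\alpha,\qquad \bar p=w^{\alpha+1}/(\alpha+1),\qquad v=0\qquad (r<R).\tag{1.2}$$
It is isentropic when $\gamma=1+1/\alpha$, and is then the *Lane–Emden star*. The square of its sound speed vanishes simply at the surface. This is the physical vacuum condition, which takes the place of the Taylor sign condition for a gas.

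Our starting point is the work of Luo, Trivisa and Zeng [LTZ] on the same fluid equations with positive surface pressure and an electric potential. They found sign conditions that give high order estimates for a short time. The next question is for how long such estimates last near an equilibrium. Their conditions imply $D_tv\cdot N>0$ on the surface, so no static state satisfies them. For the attractive coupling (1.1) the static states do satisfy the sign condition, and the question becomes the nonlinear stability problem for Lane–Emden stars.

These stars are linearly stable for $\gamma>4/3$ [Li]. The nonlinear stability theorems of Rein [Re] and Luo–Smoller [LS] control an energy distance and assume that the solution exists. Hadžić and Jang [HJ1] point out that full nonlinear stability is open. Sound waves in a star neither escape nor decay, and the equations are genuinely nonlinear. One might therefore expect a perturbation of size $\epsilon$ to form a shock at time about $\epsilon^{-1}$.

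We prove that, **for almost every $\gamma>4/3$, small regular radial perturbations of the Lane–Emden star remain classical and small for longer than any power of $\epsilon^{-1}$.** Theorem 3.2 gives this under a non-resonance condition, and Theorem 4.1 verifies the condition.

### 1.2 Some remarks

The solution is kept near a finite dimensional manifold built from the first $\epsilon^{-\delta}$ modes of oscillation. We do not follow an individual orbit on this manifold, so resonances among finitely many modes are allowed.

Motion transverse to the manifold is governed by a wave operator that is singular at the center and at the surface. In null coordinates it becomes the static operator plus a bounded potential. Higher derivatives then grow at most polynomially in time, and the lowest norm is controlled by pairing with approximate Floquet solutions.

The frequencies of the star are not explicit. Their non-resonance follows from a symmetry of their asymptotic expansion and from their values in the limit $\alpha\to0$.

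The result is restricted to radial motions, and the regularity required of the data grows with $M$. The exceptional null set is not explicit. In particular, we do not decide the isentropic case $\gamma=5/3$. We make no claim about infinite time.

### 1.3 Related works

For the local theory of liquids, see [Ld, LTZ, LZ]. For physical vacuum, see [CS, JM, LXZ1, GL]. Instability of stars is studied in [J1, LW], global expanding solutions in [HJ1, HJ2], and asymptotic stability with viscosity in [LXZ2]. Global radial weak solutions and their stability in the energy topology are treated in [CHWY, LWZ]. Those results allow shocks.

The closest works are by Makino [Ma] and Jang [J2]. They justify linear pulsations near Lane–Emden stars on intervals that grow as the amplitude decreases. We know of no earlier lower bound beyond order $\epsilon^{-1}$ for the classical lifespan of general small radial data.

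Almost global existence for almost every parameter is known for other equations through normal forms [BG, De, BD]. We also borrow three specific ideas:

- splitting low and high modes at an $\epsilon$-dependent threshold, with loss of derivatives, as in [BFG];
- modulation by symplectic orthogonality, as in soliton theory [FGJS];
- null coordinates, used for linear quasi-periodic wave operators on the circle in [ChS] (see also [BFPT]).

Temple and Young [TY] have emphasized non-resonance as a mechanism that prevents shocks in one-dimensional gas dynamics.

### 1.4 Organization of the paper and notations

Section 2 contains the Lagrangian formulation, elliptic estimates and the local theory. Section 3 treats non-resonant stars. Section 4 proves that almost every star is non-resonant.

Throughout, $\gamma>4/3$ and $\langle j\rangle=1+|j|$. We write $A\lesssim B$ for $A\le CB$ with $C$ independent of $\epsilon$ and of time.

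## 2. Preliminaries

Put
$$\Lambda=\frac1\pi\int_0^Rw^{-1/2}dr,\qquad \sigma=\frac1\Lambda\int_0^rw^{-1/2}dr\in(0,\pi),\qquad \mu=r^4w^{\alpha+1/2}.$$
Let the particle with equilibrium position $x$ be at $(1+y(t,|x|))x$, keeping its entropy. Its density is $\bar\rho/\mathcal J$, where $\mathcal J=(1+y)^2(1+y+ry_r)$. With time unit $\Lambda\sqrt{(\alpha+1)/\gamma}$, system (1.1) becomes
$$F(y):=y_{tt}+\mathcal N(y)=0,\tag{2.1}$$
$$\mathcal N(y)=\frac{\Lambda^2}{\gamma r}\Big[(1+y)^2w\,\partial_r\mathcal J^{-\gamma}+(\alpha+1)w'\big((1+y)^2\mathcal J^{-\gamma}-(1+y)^{-2}\big)\Big].$$

**Lemma 2.1.** *Near $\sigma=0$, the functions $r/\sigma$, $w$, $w'/r$ are analytic in $\sigma^2$. Near $d=\pi-\sigma=0$, the functions $r$, $w'$, $\sqrt w/d$ are convergent power series in $(d^2,d^{2\alpha+2})$. These series and $\Lambda$ depend analytically on $\alpha\in[0,5)$.*

*Proof.* The statement at the center is classical. Let $f=-w'$. For $0\le w\le1/2$ we have $dr/dw=-1/f$ and $df/dw=2/r-w^\alpha/f$. Since $w^\alpha$ is holomorphic in $\alpha$ with values in $L^1(dw)$, the numbers $R$, $f(R)>0$ and $\Lambda$ are analytic in $\alpha$. With $u=\sqrt w/d$,
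$$(d\partial_d+1)u=\tfrac12\Lambda f,\qquad d\partial_dr=-\Lambda d^2u,\qquad d\partial_df=2\Lambda d^2uf/r-\Lambda d^{2\alpha+2}u^{2\alpha+1}.$$
Eliminate $u$ by the first equation. The other two are solved by contraction among absolutely convergent series in $(d^2,d^{2\alpha+2})$ on a small polydisc. ∎

In particular $\mu$ vanishes to order $4$ at the center and to order $2\alpha+1$ at the surface. From now on $d$ denotes the distance to the endpoint under consideration.

**Definition 2.2.** Let $z=\cos\sigma$, $\xi=\log\tan(\sigma/2)$ and $Z=\sin\sigma\,\partial_\sigma=\partial_\xi$. Write $\partial^I=\partial_t^iZ^l$ for $I=(i,l)$. The space $\mathcal B$ consists of the functions all of whose derivatives $\partial^I$ are bounded. We write $f\in\mathcal B^i$ if $f,\partial_zf,\dots,\partial_z^if\in\mathcal B$.

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and the bilinear product of $L^2(\mu\,d\sigma)$. At a fixed time, set
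$$|f|_k=\sum_{|I|\le k}\sup_\sigma|\partial^If|,\qquad \|f\|_k=\sum_{|I|\le k}\|\partial^If\|,$$
$$E(h)=\|h\|+\|h_t\|+\|h_\sigma\|,\qquad E_k(h)=\sum_{i\le k}E(\partial_t^ih),$$
$$\Gamma_0h=(h,h_z,Zh_z),\qquad \Gamma h=(\Gamma_0h,h_t,h_{tt},Zh_t).$$

These spaces are algebras, stable under $\partial_t$, $Z$ and composition with smooth functions. A function $f\in\mathcal B$ lies in $\mathcal B^1$ exactly when $\cosh^2\xi\,Zf\in\mathcal B$. Hence $\mathcal B$ and $\mathcal B^1$ are invariant under changes of $(t,\xi)$ that differ from the identity by a small element of $\mathcal B^1$. Near an endpoint, both spaces are preserved by the averages
$$f\mapsto\int_0^1\theta^\nu f(\theta d)\,d\theta,\qquad\nu\ge0,\tag{2.2}$$
because $d\partial_d$ and $d^{-1}\partial_d$ are homogeneous.

By Lemma 2.1, $\mathcal N(y)$ is a smooth function of $\Gamma_0y$, with coefficients in $\mathcal B^1$, for $|\Gamma_0y|\le\delta_0$. Here $\delta_0>0$ is fixed and small. The variation of $\mathcal J$ in the direction $h$ is $r^{-2}\partial_r(r^3(1+y)^2h)$. This gives
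$$\mathcal N'(y)h=-\mu^{-1}\partial_\sigma(\mu c^2h_\sigma)+Vh=Z(c^2h_z)+(z+Z\log\mu)c^2h_z+Vh,\tag{2.3}$$
where $c^2=(1+y)^4\mathcal J^{-\gamma-1}$ and $V=\mathcal N'(y)1$. We write $L(y)=\partial_t^2+\mathcal N'(y)$. At $y=0$,
$$c=1,\qquad V=V_0=-\Lambda^2(\alpha+1)(3-4/\gamma)\,w'/r,\qquad \min V_0>0.$$

Since $\mathcal N'(y)$ is symmetric, solutions in $\mathcal B^1$ conserve
$$\tfrac12\|y_t\|^2+\int_0^1(1-\theta)\langle\mathcal N'(\theta y)y,y\rangle\,d\theta.$$
Therefore, while $|\Gamma_0y|\le\delta_0$,
$$E(y)(t)\lesssim E(y)(0).\tag{2.4}$$

Let $H$ be the Friedrichs extension of $\mathcal N'(0)$. Its domain contains the time-independent elements of $\mathcal B^1$. Multiplication by $\mu^{1/2}$ turns $H$ into $-\partial_\sigma^2+U$, with $U=\mu^{-1/2}(\mu^{1/2})''+V_0$. At either endpoint,
$$U=d^{-2}Q(d^2,d^{2\alpha+2}),\qquad Q(0,0)=\nu^2-\tfrac14,\tag{2.5}$$
with $Q$ analytic, $\nu=3/2$ at the center and $\nu=\alpha$ at the surface. So $U$ differs by a bounded function from the Jacobi potential
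$$\frac{1}{2\sin^2(\sigma/2)}+\frac{\alpha^2-1/4}{4\cos^2(\sigma/2)},$$
whose eigenvalues are $(j+\beta)^2$, $j\ge0$, with $\beta=\alpha/2+5/4$. Thus $H$ has simple eigenvalues $\omega_j^2>0$, with a real orthonormal eigenbasis $\varphi_j$, and
$$\omega_j=j+\beta+O(\langle j\rangle^{-1}).\tag{2.6}$$

**Lemma 2.3.** *Let $\varpi=(\mu\sin\sigma)^{1/2}$. Let $\mathsf n$ be $\|\cdot\|$ or one of the norms $\sup\varpi^\vartheta|\cdot|$, $0\le\vartheta\le1$.*

(i) *If $|\Gamma_0y|\le\delta_0$ and $h$ is in the domain of $\mathcal N'(y)$, then $\mathsf n(\Gamma_0h)\lesssim\mathsf n(\mathcal N'(y)h)+\mathsf n(h)$.*

(ii) *We have $\sup\varpi|f|\lesssim\|f\|+\|Zf\|$. For $\vartheta\ge1/6$, we have $\sup\varpi^{\vartheta-1/6}|h|\lesssim\sup\varpi^\vartheta(|h|+|h_z|)$.*

(iii) *If $h\in\mathrm{Dom}\,H$ and $(H-\lambda)h=f\in\mathcal B^i$, $i=0,1$, then $h\in\mathcal B^{i+1}$. Each seminorm of $h$ is bounded by $C\langle\lambda\rangle^C$ times the sum of $\|h\|$ and the seminorm of $f$ with the same number of $Z$-derivatives.*

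*Proof.* The flux $\mu c^2h_\sigma$ is the integral of $\mu(Vh-\mathcal N'(y)h)$ from either endpoint. Up to bounded factors, $h_z$ is therefore an average (2.2) of $Vh-\mathcal N'(y)h$, with exponent equal to the vanishing order of $\mu$. By Minkowski's inequality this average is bounded for each $\mathsf n$. Formula (2.3) then controls $Zh_z$. This proves (i).

The first part of (ii) is Sobolev's inequality in $\xi$, since $\mu\,d\sigma=\varpi^2d\xi$. The second follows by integrating $h_z$, since $\varpi^{1/6}\gtrsim d$.

For (iii), alternate (i) and (ii) six times to bound $\sup|\Gamma_0h|$. Further $Z$-derivatives follow from (2.3). When $f\in\mathcal B^1$, the averaging formula gives $h_z\in\mathcal B^1$. ∎

**Lemma 2.4.** *Let $y,y^\flat\in\mathcal B^1$ satisfy $|\Gamma_0y|,|\Gamma_0y^\flat|\le\delta_0$ and $F(y)=0$. Then $e=y-y^\flat$ obeys*
$$\|\Gamma e\|_k+|\Gamma e|_{k-13}\le C\big(E_{k+1}(e)+|F(y^\flat)|_k\big).$$
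*The second term is omitted if $k<13$. The constant depends only on $k$, $|\Gamma y^\flat|_k$ and $|\Gamma e|_{\lfloor k/2\rfloor}$.*

*Proof.* Apply $\partial^I$, $1\le|I|\le k$, to $F(y)-F(y^\flat)$. In each resulting product, at most one factor $\partial^{I'}\Gamma_0e$ has $|I'|>k/2$. Hence
$$\mathcal N'(y)\partial^Ie=-\partial^Ie_{tt}-\partial^IF(y^\flat)+O\Big(\sum_{|I'|<|I|}|\partial^{I'}\Gamma_0e|\Big).\tag{2.7}$$
For $I=0$ the same holds with the operator $\int_0^1\mathcal N'(y^\flat+\theta e)\,d\theta$, which again has the form (2.3).

If $\partial^I$ contains at most one $Z$, then $\|\partial^Ie_{tt}\|\lesssim E_{k+1}(e)$. Otherwise $\partial^Ie_{tt}$ is controlled by $\Gamma_0\partial^{I'}e$, where $|I'|=|I|$ and $I'$ has two fewer $Z$'s. Lemma 2.3(i), with induction on $|I|$ and then on the number of $Z$'s, bounds $\|\Gamma e\|_k$.

Lemma 2.3(ii) now bounds $\varpi\,\partial^I\Gamma e$ for $|I|\le k-1$. Each further use of (ii), (2.7) and (i) lowers the power of $\varpi$ by $1/6$ and costs two derivatives. Six steps remove the weight. ∎

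**Definition 2.5.** Given $(y_0,y_1)=(y,y_t)|_{t=0}$, compute $y_i=\partial_t^iy|_{t=0}$ from (2.1). The data are *regular* if $|\Gamma_0y_0|\le\delta_0/2$ and every $y_i$ lies in $\mathcal B^1$. Their *size of order $S$* is $\sum_{i\le S}[y_i]_S$, where
$$[f]_k=\sum_{l\le k}\sup\big(|Z^lf|+|Z^lf_z|\big).$$

The conditions on the $y_i$ are the compatibility conditions needed for a solution in $\mathcal B^1$. They hold, for example, for every smooth radial perturbation supported away from the surface.

**Lemma 2.6.** *Regular data have a unique local solution in $\mathcal B^1$. It can be continued while $|\Gamma_0y|\le\delta_0/2$ and $|\Gamma y|_{30}$ stays bounded.*

*Proof.* As in [Ma], we use Hamilton's theorem [Ha, III.1.1.1]: a smooth tame map between tame spaces is locally invertible if its derivatives have a smooth tame family of inverses.

On a compact time interval, $\mathcal B$ is the space $C_b^\infty$ of a strip in $(t,\xi)$. The map $h\mapsto(h|_{z=0},h_z)$ identifies $\mathcal B^1$ with $C^\infty\times\mathcal B$. These spaces are tame, and so are their subspaces of functions flat at $t=0$. By Borel's lemma, choose $y^*\in\mathcal B^1$ with time derivatives $y_i$ at $t=0$. On a short interval, $e\mapsto F(y^*+e)$ is a smooth tame map between the flat subspaces of $\mathcal B^1$ and $\mathcal B$, defined near $0$.

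For flat $f$, the Galerkin method gives a unique flat solution of $L(y)h=f$ that is smooth in $t$ with values in the form domain. The usual energy inequality gives
$$E(\partial_t^kh)(t)\lesssim\int_0^t\Big(\|\partial_t^kf\|+\sum_{i=1}^k(1+|\Gamma y|_i)\|\Gamma_0\partial_t^{k-i}h\|\Big).$$
Here the norms of $y$ are suprema over the interval. Repeat the inductions of Lemma 2.4 for this linear equation, always placing the coefficients in $L^\infty$. Gronwall's inequality and interpolation of the norms $|\Gamma y|_i$ give $h\in\mathcal B^1$ and
$$|\Gamma h|_k\le C_k\big(|f|_{k+k_0}+|\Gamma y|_{k+k_0}|f|_{k_0}\big),$$
with fixed $k_0$ and suprema in time. The resolvent identity shows that this family of inverses is smooth tame.

The image of our map thus contains a neighborhood of $F(y^*)$. It contains a small forward time translate of $F(y^*)$, extended by zero. This translate vanishes near $t=0$, which proves existence. Uniqueness follows from the energy inequality for a difference of solutions.

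Finally, the energy inequality and Lemma 2.4 with $y^\flat=0$ show that a bound on $|\Gamma y|_k$ gives bounds on $E_{2k}(y)$ and $|\Gamma y|_{2k-14}$ on finite intervals. Starting from $k=30$, all seminorms stay bounded. The solution can therefore be restarted. ∎

## 3. The Euler–Poisson equations near a non-resonant star

For a finitely supported integer sequence $\ell$, let $|\ell|=\sum|\ell_j|$. Let $\langle\ell\rangle$ be one plus the largest index in its support, with $\langle0\rangle=1$.

**Definition 3.1.** The star is *non-resonant* if for every $n$ there is $C_n$ with the following property. For all $|\ell|\le n$ and $m\in\mathbb Z$, either
$$|\ell\cdot\omega-m|\ge C_n^{-1}\langle\ell\rangle^{-C_n},\tag{3.1}$$
or else $\ell\cdot\omega=m=0$ and $\langle\ell\rangle\le C_n$.

**Theorem 3.2.** *Let the polytrope (1.2) be non-resonant, and let $M\ge30$ be an integer. There are $S$ and $\epsilon_0>0$ with the following property. If regular data have size of order $S$ at most $\epsilon\le\epsilon_0$, then (2.1) has a unique solution in $\mathcal B^1$ on $|t|\le\epsilon^{-M}$. On this interval,*
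$$E(y)\le C\epsilon,\qquad |\Gamma y|_M\le\epsilon^{1-1/M}.\tag{3.2}$$

**Remark.** By (3.2), the quantities $v$, $\nabla v$, the relative change of density along particles, and the displacement of the surface are uniformly $O(\epsilon^{1-1/M})$. The squared sound speed is $\frac{\gamma}{\alpha+1}w\mathcal J^{1-\gamma}$, so the physical vacuum condition holds uniformly.

We choose, in this order, a large integer $n$, a small $\delta>0$, a large $S$, and a small $\epsilon_0$. Put
$$J=\lfloor\epsilon^{-\delta}\rfloor,\qquad\eta=\epsilon^{n/4}.$$
The exponents in the finitely many factors $J^C$ below depend on $M$ and $n$ but not on $\delta$. We may thus assume $J^C\le\epsilon^{-1/(2M)}$.

A quantity is called **small** if it is $O(\epsilon J^C)$. It is called **negligible**, written $\mathrm{negl}$, if it is $O(\epsilon^{-C_0}\eta^2)$ with $C_0$ depending on $M$ only. In particular $J^C\epsilon^n$ is negligible. We take $n$ so large that $\mathrm{negl}=o(\eta)$ and $\eta\epsilon^{-M}=o(1)$.

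### 3.1 An almost invariant manifold

Let $a=(a_j)_{j\ge0}$ be complex amplitudes. A monomial $a^{\mathbf m}=\prod a_j^{m_j^+}\bar a_j^{m_j^-}$ has degree $|\mathbf m|$ and frequency $\theta_{\mathbf m}=\sum(m_j^+-m_j^-)\omega_j$. Its height $\langle\mathbf m\rangle$ is one plus the largest index that occurs in it.

**Lemma 3.3.** *There are a real polynomial $Y$ and a vector field $X$,*
$$Y(a)=\sum_j(a_j+\bar a_j)\varphi_j+\sum_{2\le|\mathbf m|\le n}Y_{\mathbf m}a^{\mathbf m},\qquad X_j(a)=i\omega_ja_j+\sum_{\substack{2\le|\mathbf m|\le n\\ \theta_{\mathbf m}=\omega_j}}X_{j,\mathbf m}a^{\mathbf m},$$
*with the following properties. If $\mathcal D$ is differentiation along $\dot a=X(a)$, then $\mathcal R=\mathcal D^2Y+\mathcal N(Y)$ has no terms of degree $\le n$. The coefficients of $X$, and each $\mathcal B^2$ seminorm of the coefficients of $Y$, are polynomially bounded in the height. For large $J$, the subspace $\mathbb C^{J+1}=\{a_j=0\text{ for }j>J\}$ is invariant under $X$.*

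*Proof.* The linear terms are covered by Lemma 2.3(iii). Proceed by induction on the degree. The coefficient of $a^{\mathbf m}$ must satisfy
$$(H-\theta_{\mathbf m}^2)Y_{\mathbf m}+2i\theta_{\mathbf m}X_{j,\mathbf m}\varphi_j=G_{\mathbf m}.$$
The second term is present only if $\theta_{\mathbf m}=\omega_j$. Negative frequencies are obtained by conjugation. The function $G_{\mathbf m}\in\mathcal B^1$ is a finite expression in coefficients of lower degree and of height $O(\langle\mathbf m\rangle)$.

In the resonant case, choose $X_{j,\mathbf m}$ to cancel the $\varphi_j$ component of $G_{\mathbf m}$, and take $Y_{\mathbf m}\perp\varphi_j$. Condition (3.1) bounds $\|Y_{\mathbf m}\|$ polynomially. Lemma 2.3(iii) gives the other seminorms.

For $j>C_{n+1}$, a monomial of degree $\le n$ and frequency $\omega_j$ must contain $a_j$. This proves the invariance. ∎

**Lemma 3.4.** *If $S$ is large, there is $a^0\in\mathbb C^{J+1}$ with $|a^0|\lesssim\epsilon$ and $[y_i-\mathcal D^iY(a^0)]_{3M}\lesssim\epsilon^n$ for $i\le3M$.*

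*Proof.* Let $|a|_{(k)}=\sum\langle j\rangle^k|a_j|$. For each $0\le\nu\le n$ and each $k$, we claim that for large $S$ there is $a$ with
$$|a|_{(k)}\lesssim\epsilon,\qquad [y_i-\mathcal D^iY(a)]_k\lesssim\epsilon^{\nu+1}\quad(i\le k).$$
The series converge by Lemma 3.3 when $a$ decays sufficiently fast. For $\nu=0$, take $a=0$.

Assume the claim for $\nu-1$, with an index $k''\gg k'\gg k$. Put $e_i=y_i-\mathcal D^iY(a)$. Since $\mathcal N-H$ is at least quadratic,
$$e_{i+2}+He_i=O(\epsilon^{\nu+1})\qquad(i\le k'),$$
with $k'$ derivatives $Z$ in $L^\infty$.

Let $u=\sum(b_je^{i\omega_jt}+\text{c.c.})\varphi_j$ be the linear solution whose time derivatives of orders $k'$ and $k'+1$ at $t=0$ are $e_{k'}$ and $e_{k'+1}$. Then $|b_j|\lesssim\epsilon^\nu\langle j\rangle^{-k'}$. Apply $H^{-1}$ and Lemma 2.3(iii), descending in $i$. This gives
$$[e_i-\partial_t^iu(0)]_k\lesssim\epsilon^{\nu+1}.$$
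For $i\le k$ we also have $\mathcal D^iY(a+b)=\mathcal D^iY(a)+\partial_t^iu(0)+O(\epsilon^{\nu+1})$. So $a+b$ satisfies the claim for $\nu$.

Finally, take $\nu=n$ and discard the amplitudes with $j>J$. The error is $O(\epsilon J^{C-k})$, which is $O(\epsilon^n)$ for large $k$. ∎

From now on $a\in\mathbb C^{J+1}$, regarded as a real vector space. Put $\mathbf y=(y,y_t)$, $\mathbf Y=(Y,\mathcal DY)$, and
$$\Omega\big((h_0,h_1),(k_0,k_1)\big)=\langle h_1,k_0\rangle-\langle h_0,k_1\rangle.$$
Let $y$ be a solution on $[0,t_*]$, with $t_*\le\epsilon^{-M}$ and $|\Gamma_0y|\le\delta_0/2$. Define $a(t)$ by
$$\Omega\big(\mathbf y-\mathbf Y(a),\mathbf Y'(a)b\big)=0\qquad\text{for all }b\in\mathbb C^{J+1}.\tag{3.3}$$
The linear part of (3.3) says that $a$ consists of the first $J+1$ linear amplitudes of $\mathbf y$. By (2.4), the remaining terms give a contraction on $|a|\le\epsilon^{3/4}$. Hence $a(t)$ is smooth, $|a(t)|\lesssim\epsilon$, and $a(0)-a^0$ is negligible.

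For each integer $i\in[0,t_*]$, let $a^{(i)}$ be the trajectory of $X$ with $a^{(i)}(i)=a(i)$. Fix a smooth $\chi$ equal to $0$ near $0$ and to $1$ near $1$. Set $a^\flat=a^{(0)}$ on $[-1,1]$, and
$$a^\flat=a^{(i-1)}+\chi(t-i)\big(a^{(i)}-a^{(i-1)}\big)\quad\text{on }[i,i+1],\quad i\ge1.$$
Continue $a^\flat$ for one more unit of time along the last trajectory. Note that $a^\flat(t)$ does not depend on the future of $y$. Put
$$y^\flat=Y(a^\flat),\qquad e=y-y^\flat.$$
By Lemma 3.4, $|\Gamma e|_{2M}$ is negligible at $t=0$. Our a priori assumption is
$$|\Gamma e|_M+|a-a^\flat|\le\eta\qquad\text{on }[0,t_*].\tag{3.4}$$

### 3.2 Regularity estimates

In this subsection the bounds on functions built from $a^\flat$ hold with any fixed number of derivatives $\partial^I$. That number may depend on $M$ and $n$.

**Lemma 3.5.** *Under (3.4), $\sup|a-a^\flat|$ is negligible. The functions $\dot a^\flat-X(a^\flat)$ and $F(y^\flat)$ are negligible, and $y^\flat$ is small in $\mathcal B^2$.*

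*Proof.* Let $\mathbf F(h_0,h_1)=(h_1,-\mathcal N(h_0))$ and $\mathbf R=(0,-\mathcal R)$. Then $\mathbf F(\mathbf Y)=\mathbf Y'X+\mathbf R$. Put $\mathbf e=\mathbf y-\mathbf Y(a)$ and $\varrho=\dot a-X(a)$. We have
$$\dot{\mathbf e}=\mathbf F'(\mathbf Y)\mathbf e+\mathbf Q+\mathbf R-\mathbf Y'\varrho,$$
where the quadratic remainder $\mathbf Q$ is $O(J^C\eta^2)$ by (3.4).

Differentiate (3.3) in time. The operator $\mathbf F'$ is skew for $\Omega$, and
$$\mathbf F'(\mathbf Y)\mathbf Y'b=\mathbf Y''(b,X)+\mathbf Y'X'b+\mathbf R'b.$$
The terms containing $\mathbf Y''(b,X)$ cancel. The term containing $\mathbf Y'X'b$ vanishes by (3.3). What remains is
$$\Omega(\mathbf Y'\varrho,\mathbf Y'b)-\Omega(\mathbf e,\mathbf Y''(\varrho,b))=\Omega(\mathbf Q+\mathbf R,\mathbf Y'b)-\Omega(\mathbf e,\mathbf R'b).$$
The left side is a small perturbation of a uniformly nondegenerate form in $(\varrho,b)$. Thus $\varrho$ is negligible.

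The linear part of $X$ generates isometries, and its nonlinear part has a small Lipschitz constant. Hence $a-a^{(i)}$ is negligible for $|t-i|\le2$. Derivatives of $a^{(i)}-a^{(i-1)}$ cost only factors $J^C$. All the assertions follow. ∎

**Lemma 3.6.** *There are a real polynomial $\lambda(a)=1+O(a)$, a time $\tau=\int_0^t\lambda(a^\flat)\,dt$, coordinates $\Phi(t,\sigma)=(T,\Sigma)$, and functions $g,\Theta$ with the following properties. The functions*
$$T-\tau,\qquad(\Sigma-\sigma)/\sin\sigma,\qquad g-1,\qquad\Theta-1$$
*are small in $\mathcal B^1$. Write $\tilde h=(gh)\circ\Phi^{-1}$ and $\hat a=a^\flat\circ\tau^{-1}$. There is a real potential*
$$W(T,\Sigma)=\sum_{1\le|\mathbf m|\le n}W_{\mathbf m}(\Sigma)\,\hat a(T)^{\mathbf m},\qquad W_{\mathbf m}=O(J^C)\text{ in }\mathcal B,$$
*such that the operator $L^\sharp$ defined by $(\Theta^{-1}L^\sharp h)^\sim=(\partial_T^2+H+W)\tilde h$ satisfies*
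$$h_1\,L^\sharp h_2\;\mu(\sigma)\,dt\,d\sigma=\tilde h_1\,(\partial_T^2+H+W)\tilde h_2\;\mu(\Sigma)\,dT\,d\Sigma,\tag{3.5}$$
$$L(y^\flat)-L^\sharp=\sum_{i,j\in\{t,\sigma\}}\mu^{-1}\partial_i\,\mu G^{ij}\partial_j+G^0.\tag{3.6}$$
*Here $G^{ij}$ is symmetric, and $G^{tt}$, $G^{\sigma\sigma}$, $G^{t\sigma}/\sin\sigma$, $G^0$ are negligible in $\mathcal B$.*

*Proof. Step 1: the coordinates.* Let $c=c(y^\flat)$. The functions $T\pm\Sigma$ are null coordinates if
$$cT_\sigma=\Sigma_t,\qquad c\Sigma_\sigma=T_t.\tag{3.7}$$
We seek $T=\tau+A(a^\flat,\sigma)$ and $\Sigma=\sigma+B(a^\flat,\sigma)$. Here $A,B$ are polynomials of degree $n$ without constant terms, and $B=0$ at both endpoints. We require
$$A_\sigma=c(Y)^{-1}\mathcal DB,\qquad 1+B_\sigma=c(Y)^{-1}(\lambda+\mathcal DA)$$
through degree $n$. The coefficient of $a^{\mathbf m}$ gives
$$A_{\mathbf m}'=i\theta_{\mathbf m}B_{\mathbf m}+f_1,\qquad B_{\mathbf m}'=i\theta_{\mathbf m}A_{\mathbf m}+\lambda_{\mathbf m}+f_2,\qquad B_{\mathbf m}(0)=B_{\mathbf m}(\pi)=0.$$
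By induction, $f_1\in\sin\sigma\,\mathcal B^1$ and $f_2\in\mathcal B^1$ are known and of size $J^C$.

If $\theta_{\mathbf m}\ne0$, set $\lambda_{\mathbf m}=0$ and adjust $A_{\mathbf m}(0)$. This requires division by $\sin\pi\theta_{\mathbf m}$, whose modulus is at least $J^{-C}$ by Definition 3.1. If $\theta_{\mathbf m}=0$, set $A_{\mathbf m}(0)=0$ and adjust $\lambda_{\mathbf m}$.

The equations give $A_{\mathbf m},B_{\mathbf m},B_{\mathbf m}'\in\mathcal B$. Using (2.2) and the equations in turn, we then obtain
$$B_{\mathbf m}\in\sin\sigma\,\mathcal B,\qquad A_{\mathbf m}\in\mathcal B^1,\qquad B_{\mathbf m}'\in\mathcal B^1,\qquad B_{\mathbf m}\in\sin\sigma\,\mathcal B^1.$$
All bounds are $J^C$, which closes the induction.

By Lemma 3.5, (3.7) holds up to negligible errors, and the first error carries a factor $\sin\sigma$. In the variables $(\tau,\xi)$, the map $\Phi$ differs from the identity by a small element of $\mathcal B^1$. It is therefore a diffeomorphism onto its image that preserves $\mathcal B$ and $\mathcal B^1$.

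*Step 2: the principal part.* Put
$$\Delta=T_t\Sigma_\sigma-T_\sigma\Sigma_t,\qquad g^2=c\,\mu(\sigma)/\mu(\Sigma),\qquad\Theta=c\Delta.$$
Since $Z\log\mu\in\mathcal B^1$, both $g-1$ and $\Theta-1$ are small in $\mathcal B^1$. These definitions give (3.5) for any $W$.

Thus $L^\sharp$, like $L(y^\flat)$, is real and symmetric for $\mu\,dt\,d\sigma$. The difference has the form (3.6), and $G^0$ is its value on the constant $1$. The principal quadratic form of $L^\sharp$ is
$$\frac c\Delta\Big[(T_t^2-\Sigma_t^2)h_\sigma^2-2(T_tT_\sigma-\Sigma_t\Sigma_\sigma)h_th_\sigma-(\Sigma_\sigma^2-T_\sigma^2)h_t^2\Big].$$
It equals $c^2h_\sigma^2-h_t^2$ when (3.7) is exact. This proves the bounds on $G^{ij}$.

*Step 3: the potential.* Let $L_0^\sharp$ be the operator obtained with $W=0$. It remains to approximate
$$\big(\Theta^{-1}(V-L_0^\sharp1)\big)\circ\Phi^{-1}.$$
This function is in $\mathcal B$, because $g\circ\Phi^{-1}\in\mathcal B^1$ and $H$ maps $\mathcal B^1$ to $\mathcal B$. It vanishes when $a^\flat\equiv0$.

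Expand $\Phi^{-1}$ and the compositions to order $n$ in the variables $(\tau,\xi)$. The displacement is small. By Lemma 3.5, each $\partial_\tau$ acts on functions of $\hat a$ as $\lambda^{-1}\mathcal D$, up to a negligible error. Collecting the terms of degree $\le n$ in $\hat a(T)$ gives $W$, with a negligible remainder. ∎

### 3.3 Energy estimates

**Proposition 3.7.** *Under (3.4), $|\Gamma e|_M$ is negligible on $[0,t_*]$.*

We prove this in three lemmas. The equation for $e$ is
$$L^\sharp e+\mathcal P=-F(y^\flat),\qquad \mathcal P=F(y^\flat+e)-F(y^\flat)-L^\sharp e.\tag{3.8}$$
By (3.6), $\mathcal P$ is a smooth function of $\Gamma e$ that vanishes at $0$ and has a negligible linear part. In particular, (3.4) shows that $L^\sharp e$ and $L(y)e$ are negligible in $L^\infty$.

Let $\mathcal Kh=g^{-1}\partial_T(gh)$. Then $\mathcal K-\partial_t$ is a combination of $\partial_t$, $Z$ and $1$ whose coefficients are small in $\mathcal B^1$.

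**Lemma 3.8.** *For $h\in\mathcal B^1$ and $t\le t_*$,*
$$E(h)(t)\lesssim E(h)(0)+\int_0^t\big(\|L(y)h\|+\|h\|\big).$$

*Proof.* By (3.5), the form $\mu\,\mathcal Kh\,L^\sharp h\,dt\wedge d\sigma$ equals
$$d\Big[\tfrac\mu2\big(\tilde h_T^2+\tilde h_\Sigma^2+V_0\tilde h^2\big)d\Sigma+\mu\tilde h_\Sigma\tilde h_T\,dT\Big]+\mu W\tilde h\tilde h_T\,dT\wedge d\Sigma.$$
The integral of the bracket over a slice $t=\mathrm{const}$ is comparable to $E(h)^2$. There is no flux at the endpoints. The last term contributes $O(\|h\|E(h))$ per unit time.

The operator $L(y)-L^\sharp$ has the form (3.6), with coefficients $O(\eta)$ in $|\cdot|_1$. The vector field $\partial_T$ is Lipschitz in $(t,\sigma)$ and has bounded divergence with respect to $\mu\,dt\,d\sigma$. After integration by parts, this operator therefore contributes $O(\eta E(h)^2)$ to both the slice terms and the bulk term. Since $\eta t_*=o(1)$, Gronwall's inequality completes the proof. ∎

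**Lemma 3.9.** *$E(e)$ is negligible on $[0,t_*]$.*

*Proof.* Lemma 3.8 gives
$$E(e)(t)\lesssim\mathrm{negl}+\int_0^t\|e\|.\tag{3.9}$$
This proves the lemma for $t\le3$, so assume $t_*>3$. By Fubini's theorem there is a slice $T=T_1$ inside $0<t<1$ on which the energy of $\tilde e$ is negligible. We show that $\|\tilde e\|$ is negligible on each later slice $T=T_0$ contained in $t<t_*$.

For functions of $(T,\Sigma)$, write $\Omega(h,\zeta)=\langle h_T,\zeta\rangle-\langle h,\zeta_T\rangle$. With $\tilde L=\partial_T^2+H+W$,
$$\partial_T\Omega(h,\zeta)=\langle\tilde Lh,\zeta\rangle-\langle h,\tilde L\zeta\rangle.\tag{3.10}$$
At $T=T_0$, put
$$x_j=\omega_j^{-1}\langle\tilde e_T,\varphi_j\rangle-i\langle\tilde e,\varphi_j\rangle,\qquad |x|^2=\sum_j|x_j|^2=\|\tilde e\|^2+\|H^{-1/2}\tilde e_T\|^2.$$
We claim that, uniformly in $j$,
$$\langle j\rangle|x_j|\lesssim\mathrm{negl}+\epsilon J^C|x|.\tag{3.11}$$

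*Step 1: divisors for $j>J$.* Let $\theta$ be the frequency of a monomial on $\mathbb C^{J+1}$ of degree $\le n$. Then
$$|\omega_l^2-(\omega_j+\theta)^2|\ge J^{-C}(l+j)\qquad\text{unless }\theta=0\text{ and }l=j.\tag{3.12}$$
To see this, fix a large $C_1$. If $j\le J^{C_1}$, only $l\lesssim J^{C_1}$ needs attention. Apply (3.1) to the two factors $\omega_l\pm(\omega_j+\theta)$. A vanishing combination cannot have the large index $j$ in its support, which leaves only the stated exception.

If $j>J^{C_1}$, only $l\ge j/2$ needs attention. The sum is then comparable to $l+j$. By (2.6), the difference is $l-j-\theta+O(1/j)$. Now apply (3.1) with $m=l-j$.

*Step 2: Floquet solutions.* For $j>J$ we seek
$$\zeta_j=\Psi_j(\hat a)\exp\Big(i\int_{T_1}^T\nu_j(\hat a)\Big),\qquad \Psi_j=\varphi_j+\sum\Psi_{j,\mathbf m}a^{\mathbf m},\qquad \nu_j=\omega_j+\sum\nu_{j,\mathbf m}a^{\mathbf m},$$
with sums over $1\le|\mathbf m|\le n$. We require
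$$(\lambda^{-1}\mathcal D+i\nu_j)^2\Psi_j+(H+W)\Psi_j=0$$
through degree $n$. This reads
$$\big(H-(\omega_j+\theta_{\mathbf m})^2\big)\Psi_{j,\mathbf m}-(2\omega_j+\theta_{\mathbf m})\nu_{j,\mathbf m}\varphi_j=G_{j,\mathbf m},$$
where $G_{j,\mathbf m}$ is determined by $W$ and coefficients of lower degree. If $\theta_{\mathbf m}\ne0$, take $\nu_{j,\mathbf m}=0$. If $\theta_{\mathbf m}=0$, use $\nu_{j,\mathbf m}$ to cancel the $\varphi_j$ component and take $\Psi_{j,\mathbf m}\perp\varphi_j$.

Induction and (3.12) give
$$j|\nu_{j,\mathbf m}|+j\|\Psi_{j,\mathbf m}\|+\|H^{1/2}\Psi_{j,\mathbf m}\|\le J^C.\tag{3.13}$$
Indeed, each term of $G_{j,\mathbf m}$ contains at most one factor $\omega_j$, and such a factor always multiplies an earlier coefficient of size $J^C/j$. As $W$ is bounded, $\|G_{j,\mathbf m}\|\le J^C$.

The same count, together with Lemma 3.5, gives $\|\tilde L\zeta_j\|\le\mathrm{negl}\cdot\|\zeta_j\|$ uniformly in $j$. Also
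$$\Omega(\zeta_j,\bar\zeta_j)=2i\omega_j\|\zeta_j\|^2\big(1+O(\epsilon J^C)\big).$$
Applying (3.10) to this pairing shows that $\|\zeta_j\|$ stays comparable to $1$ on the whole interval.

Now apply (3.10) to $\Omega(\tilde e,\zeta_j)$. This pairing is negligible at $T_1$, hence also at $T_0$. By (3.13), after division by the exponential factor it equals $\omega_jx_j+O(\epsilon J^C|x|)$. This proves (3.11) for $j>J$.

*Step 3: the modes $j\le J$.* Let $t_0=\tau^{-1}(T_0)$. Let $b$ be the $j$-th coordinate vector, or $i$ times that vector. Consider the trajectory of $X$ through $a(t_0)$ at time $t_0$. Let $\zeta$ be the variation of $Y$ along this trajectory when its value at $t_0$ is varied in the direction $b$.

Lemmas 3.3, 3.5 and 3.6 show that $L^\sharp\zeta$ is negligible for $|t-t_0|\le1$. The Cauchy data of $\zeta$ at $t_0$ are $\mathbf Y'(a(t_0))b$. By (3.3) and Lemma 3.5, their pairing with $(e,e_t)$ is negligible.

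Apply Green's formula for $L^\sharp$ between the slices $t=t_0$ and $T=T_0$. By (3.6), the flux through the first slice is this pairing up to a negligible error. By (3.5), the flux through the second is $\Omega(\tilde e,\tilde\zeta)$, which is therefore negligible.

At $T_0$, the Cauchy data of $\tilde\zeta$ differ from $\mathbf Y'(0)b$ by a small amount in energy norm. The two choices of $b$ give (3.11) for $j\le J$.

*Step 4.* Square and sum the bounds for $|x_j|$ in (3.11). This shows that $|x|$, and hence $\|\tilde e(T_0)\|$, is negligible. The slices cover $1\le t\le t_*-1$, so $\int_0^{t_*-1}\|e\|$ is negligible. Use (3.9), with Gronwall's inequality on the last unit interval. ∎

**Lemma 3.10.** *$E_{2M}(e)$ is negligible on $[0,t_*]$.*

*Proof.* Let $1\le i\le2M$ and $\mathcal K_1=\Theta\mathcal K\Theta^{-1}$. In the new coordinates $\partial_T$ commutes with $\partial_T^2+H$. Hence
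$$\mathcal K_1^iL^\sharp e=L^\sharp\mathcal K^ie+\sum_{l<i}O(1)\,\mathcal K^le.$$
Since the coefficients of $\mathcal K$ are in $\mathcal B^1$, each component of $[\Gamma,\mathcal K]$ is a combination of the components of $\Gamma$ with coefficients in $\mathcal B$. The chain rule and (3.4) therefore give
$$\mathcal K_1^i\mathcal P=(L(y)-L^\sharp)\mathcal K^ie+O\Big(\eta\sum_{|I|<i}|\partial^I\Gamma e|\Big).$$
Here we used that in a product at most one factor has more than $M$ derivatives. Applying $\mathcal K_1^i$ to (3.8), we obtain
$$\|L(y)\mathcal K^ie\|\lesssim\sum_{l<i}\|\mathcal K^le\|+\eta\|\Gamma e\|_{i-1}+\mathrm{negl}.$$

Put $\tilde E_i=\sum_{l\le i}E(\mathcal K^le)$. As $\mathcal K-\partial_t$ has small coefficients,
$$|E_i(e)-\tilde E_i|\lesssim\epsilon J^C\big(E_i(e)+\|\Gamma e\|_{i-1}\big).$$
Lemma 2.4 then gives $E_i(e)+\|\Gamma e\|_{i-1}\lesssim\tilde E_i+\mathrm{negl}$. Also $\|\mathcal K^ie\|\lesssim\tilde E_{i-1}$. By Lemma 3.8,
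$$\tilde E_i(t)\lesssim\mathrm{negl}+\int_0^t\big(\tilde E_{i-1}+\eta\tilde E_i\big).$$
Start from Lemma 3.9 and use induction on $i$. Each of the $2M$ steps costs a factor $C\epsilon^{-M}$, so the total power lost is independent of $n$. ∎

Proposition 3.7 follows from Lemma 3.10 and Lemma 2.4 with $k=2M-1$.

### 3.4 Proof of Theorem 3.2

Lemma 2.6 gives a local solution, and (3.4) holds strictly at $t=0$. On any interval $[0,t_*]$ with $t_*\le\epsilon^{-M}$ where (3.4) holds, Lemma 3.5 and Proposition 3.7 improve its right side to $\eta/2$. On such an interval,
$$|\Gamma y|_M\le C\epsilon J^C+\eta\le\epsilon^{1-1/M}.$$
By continuity and Lemma 2.6, the solution and these bounds extend to $t=\epsilon^{-M}$. The energy bound is (2.4). Negative times follow by time reversal. ∎

## 4. The isentropic and the monatomic Euler–Poisson equations

We now remove the non-resonance hypothesis.

**Theorem 4.1.** *The following stars are non-resonant, so the conclusion of Theorem 3.2 holds for them for every $M\ge30$:*

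(i) *the isentropic Lane–Emden star, for almost every $\gamma>4/3$;*

(ii) *the polytrope (1.2) with $\gamma=5/3$, for almost every $\alpha\in(0,5)$.*

We use $\alpha$ as the parameter in both cases. In (i), $\alpha\in(0,3)$ and $1/\gamma=\alpha/(\alpha+1)$. Put $f_j(\alpha)=\omega_j-j-\beta$.

### 4.1 Estimates for the frequencies

**Lemma 4.2.** *Each $\omega_j$ is analytic in $\alpha$, and $|\partial_\alpha^k\omega_j|\le C_k\langle j\rangle^{k+1}$ on compact parameter intervals. If $\ell\cdot\omega\equiv m\in\mathbb Z$, then $m=0$.*

*Proof.* By Lemma 2.1, $U\sin^2\sigma$ is analytic in $\alpha$ with values in $L^\infty$. By Hardy's inequality, the forms $\int(|\psi'|^2+U|\psi|^2)$ on $H_0^1$ are a holomorphic family of type (B) [Ka, Ch. VII]. The $j$-th eigenvalue has size $\langle j\rangle^2$ and gap $\gtrsim\langle j\rangle$. It is therefore holomorphic, and of that size, within distance $c/\langle j\rangle$ of a compact interval. Cauchy's estimates give the bound.

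For the last assertion, let $\alpha\to0$. Each $\omega_j$ stays bounded by the comparison behind (2.6). The solution of $Hh=\lambda h$ equal to $1$ at a given endpoint is a series as in Lemma 2.1. It is continuous in $(\alpha,\lambda)$ up to $\alpha=0$. So every limit of $\omega_j^2$ is an eigenvalue of the problem for $\alpha=0$.

In that problem $w=1-r^2/6$, the weight $\mu$ is proportional to $\sin^4(\sigma/2)\cos(\sigma/2)$, and $V_0=3/2-2/\gamma$. The eigenfunctions are Jacobi polynomials, and the eigenvalues are
$$\tfrac14\big(l(l+1)-8/\gamma\big),\qquad l=2,4,6,\dots$$
In case (i) the limit of $8/\gamma$ is $0$, and $l(l+1)$ is not a square. In case (ii) the number $l(l+1)-24/5$ has $5$-adic valuation $-1$.

Thus $m$ is an integer combination of irrational square roots of rational numbers. Each such root has trace zero in the field that they generate. Hence $m=0$. ∎

Below, $\mathrm{fp}\!\int$ denotes Hadamard's finite part at the singular endpoints.

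**Lemma 4.3.** *Let $\alpha_0$ be irrational. As $j\to\infty$,*
$$f_j(\alpha)\sim\sum_{p,q\ge0,\ p+q\ge1}c_{pq}(\alpha)\,j^{-p-(2\alpha+2)q},\tag{4.1}$$
*in the sense that each $\partial_\alpha^kf_j(\alpha_0)$ has the termwise differentiated expansion. The part with $q=0$ is the expansion of*
$$\sum_{i\ge1}d_i(\alpha)(j+\beta)^{1-2i},\qquad d_1=\frac1{2\pi}\,\mathrm{fp}\!\int_0^\pi U\,d\sigma.\tag{4.2}$$
*The function $d_1$ is analytic on the parameter interval and is not identically zero.*

*Proof. Step 1: a phase function.* The WKB equation $P^2=\omega^2-U+P^{1/2}(P^{-1/2})''$ has a formal solution
$$P=\omega+\sum_{i\ge1}P_i\omega^{1-2i},\qquad P_1=-U/2.$$
By (2.5), $P_i=d^{-2i}Q_i(d^2,d^{2\alpha+2})$ near an endpoint, with $Q_i$ analytic. Truncate the sum at $i=K$. Since $\alpha_0$ is irrational, none of these finitely many $P_i$ contains $d^{-1}$ for $\alpha$ near $\alpha_0$. Their finite part integrals are thus analytic there.

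Let $\psi$ be the solution of $-\psi''+U\psi=\omega^2\psi$ that behaves like $d^{\nu+1/2}$ at the endpoint. Put $X=\omega d$. For $X\ge X_0$, with $X_0$ large and fixed, define a Prüfer angle by
$$\cot\phi=\frac{\partial_d(P^{1/2}\psi)}{P^{3/2}\psi}.$$
Write $\phi=\Pi+\vartheta$, where $\Pi=\mathrm{fp}\!\int_0^dP$. Then
$$\partial_X\vartheta=\mathcal E\sin^2(\Pi+\vartheta),\qquad \mathcal E=O(X^{-2K-2}),\tag{4.3}$$
where $\omega P\mathcal E$ is the error in the WKB equation.

*Step 2: the endpoint.* In the variable $X$, the potential is $X^{-2}Q(h_1X^2,h_2X^{2\alpha+2})$, with $h_1=\omega^{-2}$ and $h_2=\omega^{-2\alpha-2}$. Regard $h_1,h_2$ as independent parameters. The value $\vartheta(X_0)$ is smooth in $(h_1,h_2,\alpha)$, by the Frobenius series.

The functions $X^{2K+2}\mathcal E$ and $X(\Pi-X)$ are smooth in $X^{-2}$, $h_1X^2$, $h_2X^{2\alpha+2}$ and $\alpha$. Multiply the right side of (4.3) by a cutoff in $(h_1X^2,h_2X^{2\alpha+2})$ equal to $1$ near the origin. The equation is then defined for all $X\ge X_0$.

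Each derivative in $(h_1,h_2,\alpha)$ costs at most a factor $X^{13}$. Given $k$, take $K$ large. Then the limit $\vartheta_\infty(h_1,h_2,\alpha)$ as $X\to\infty$ is $C^k$, and $\vartheta-\vartheta_\infty=O(X^{-k})$ with $k$ derivatives.

For the actual values of $h_1,h_2$, the cutoff equals $1$ up to a fixed distance from the endpoint. On the remaining compact part of $(0,\pi)$, the angle $\vartheta$ changes by $O(\omega^{-2K-1})$, also with derivatives. The number $\omega^2$ is an eigenvalue exactly when the angles from the two ends add up to a multiple of $\pi$. This gives
$$\pi\omega+\sum_{i\le K}\omega^{1-2i}\,\mathrm{fp}\!\int_0^\pi P_i+\sum_{\text{endpoints}}\vartheta_\infty(\omega^{-2},\omega^{-2\alpha-2},\alpha)+O(\omega^{-k})\in\pi\mathbb Z.\tag{4.4}$$
The error bound holds with $k$ derivatives in $(\omega,\alpha)$.

*Step 3: parity.* At $h_1=h_2=0$, the solution is a multiple of $X^{1/2}J_\nu(X)$. Hence $\vartheta_\infty=\vartheta_0:=\pi/4-\nu\pi/2$ modulo $\pi$. We claim that the pure powers of $h_1$ in the Taylor expansion of $\vartheta_\infty$ vanish, to any prescribed order if $K$ is large.

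Setting $h_2=0$ amounts to using the potential $d^{-2}Q(d^2,0)$. For this potential, Olver's expansion [Ol, Ch. 12] gives, up to normalization,
$$\psi\sim d^{1/2}J_\nu(\omega d)\sum_{i\ge0}A_i(d)\omega^{-2i}+d^{1/2}J_{\nu+1}(\omega d)\sum_{i\ge0}B_i(d)\omega^{-2i-1},$$
with real coefficients and $A_0=1$. Insert Hankel's expansions for $d$ in a fixed interval away from $0$. Then $\psi$ is proportional to $\mathrm{Im}\big(e^{i\vartheta_0+i\omega d}\,\mathsf S\big)$, where $\mathsf S$ is a power series in $1/(i\omega)$ with real coefficients and constant term $1$.

Comparing phases gives $\vartheta_\infty-\vartheta_0=\arg\mathsf S-(\Pi-\omega d)$ to the order considered. The right side is odd in $1/\omega$ and the left side is even. This proves the claim.

Now solve (4.4) by iteration, identifying the integer by (2.6). This gives (4.1). The expansions for different $K$ agree, because the exponents $p+(2\alpha_0+2)q$ are distinct. The part with $q=0$ is obtained by inverting the odd series
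$$\omega+\frac1\pi\sum_i\omega^{1-2i}\,\mathrm{fp}\!\int_0^\pi P_i=j+\beta.$$
This proves (4.2).

*Step 4: the first coefficient.* Analyticity of $d_1$ follows from Lemma 2.1. Both families contain the point $(\alpha,\gamma)=(3/2,5/3)$. There $\mu^{1/2}=r^2w$, and
$$\Lambda^{-2}U=\frac{2w}{r^2}+\frac{w'^2}{2w}+w''+\frac{7w'}{2r}.$$
Integrate the first two terms by parts. The boundary terms have zero finite part. Using the equation for $w$, we get
$$\mathrm{fp}\!\int_0^\pi U\,d\sigma=\Lambda\int_0^R\Big(2w''+\frac{9w'}{2r}\Big)\frac{dr}{\sqrt w}=\Lambda\int_0^R\Big(-2w^{3/2}+\frac{w'}{2r}\Big)\frac{dr}{\sqrt w}<0.\qquad∎$$

### 4.2 Small divisor estimates

**Proposition 4.4.** *Let $\alpha_0$ be irrational and $n\ge1$. There is an integer $C$ with the following property. For $|\ell|\le n$ and $m\in\mathbb Z$, the function $G=\ell\cdot\omega-m$ either vanishes identically and has $\langle\ell\rangle\le C$, or satisfies*
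$$\max_{k\le C}|\partial_\alpha^kG(\alpha_0)|\ge C^{-1}\langle\ell\rangle^{-C}.\tag{4.5}$$

Two lemmas prepare the proof.

**Lemma 4.5.** *The formal expansions in $j$ of $\partial_\alpha^kf_j(\alpha_0)$, $k\ge0$, span an infinite dimensional space.*

*Proof.* It suffices to treat their parts with $q=0$. Apply the linear substitution $j^{-p-1}\mapsto\zeta^p/p!$ to (4.2), and put $x=\alpha-\alpha_0$. We obtain the formal series
$$D(x,\zeta)=e^{-\beta\zeta}\sum_{i\ge1}d_i\frac{\zeta^{2i-2}}{(2i-2)!},\qquad 2\beta=2\beta_0+x.$$
It is nonzero by Lemma 4.3. The sum is even in $\zeta$, so
$$e^{x\zeta}D(x,\zeta)=e^{-2\beta_0\zeta}D(x,-\zeta).$$

Suppose that the span is finite dimensional. Then $D$ belongs to the algebraic tensor product $\mathbb C[[x]]\otimes\mathbb C[[\zeta]]$. By the identity above, so does $e^{x\zeta}D$. The finitely many factors in $x$ of $e^{x\zeta}D$ are annihilated by a nonzero differential operator $\mathcal L(x,\partial_x)$, given by a Wronskian. Hence
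$$\mathcal L(x,\partial_x+\zeta)D=0.$$

Expand $D$ in a basis of $\mathbb C((\zeta))$ over $\mathbb C(\zeta)$. Each component is annihilated separately. After clearing denominators in a nonzero component, we find a nonzero polynomial in $\zeta$, with coefficients in $\mathbb C[[x]]$, that is annihilated by $\mathcal L(x,\partial_x+\zeta)$.

But the top coefficient in $\zeta$ of its image is the product of its own top coefficient and the leading coefficient of $\mathcal L$. This product is nonzero, a contradiction. ∎

**Lemma 4.6.** *Given $l$ and $\kappa\ge1$, there are $k_0,C,A_0$ with the following property. For all integers $A_0\le j_1<\dots<j_l\le j_1^\kappa$ and all nonzero $(b_1,\dots,b_l)\in\mathbb Z^l$,*
$$\max_{k\le k_0}\Big|\sum_ib_i\,\partial_\alpha^kf_{j_i}(\alpha_0)\Big|\ge j_1^{-C}.$$

*Proof.* By Lemma 4.5 and Gaussian elimination, there are $l$ fixed linear combinations of the sequences $\partial_\alpha^kf_j(\alpha_0)$ whose expansions have distinct leading monomials $j^{-\lambda}(\log j)^p$. Truncate the expansions with error $O(j^{-K})$. This gives functions $g_1,\dots,g_l$ of a real variable $x$.

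The parts of these functions that carry their leading powers have the form $x^{-\lambda_i}p_i(\log x)$, with $p_i$ polynomials, and are linearly independent. So each Wronskian $W_i=W(g_1,\dots,g_i)$ is asymptotic to a nonzero multiple of a monomial in $x$ and $\log x$. This monomial is independent of the large number $K$.

It follows that, for large $x_1<\dots<x_l$, the determinant $\det(g_i(x_p))$ has constant sign and
$$|\det(g_i(x_p))|\gtrsim x_l^{-C_1}\min\big(1,\min_p(x_{p+1}-x_p)\big)^{C_1},$$
with $C_1$ independent of $K$. This is a quantitative form of Pólya's criterion [Po]. To prove it, use induction on $l$ and the identity
$$\det(g_i(x_p))=\prod_pg_1(x_p)\int_{x_1}^{x_2}\!\!\cdots\!\int_{x_{l-1}}^{x_l}\det\big((g_{i+1}/g_1)'(t_p)\big)\,dt.$$
The new functions have Wronskians $W_{i+1}/g_1^{i+1}$, whose moduli again lie between two powers of $x$. The integrand therefore has constant sign. Restricting each $t_p$ to the middle third of its interval gives the lower bound.

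Take $x_p=j_p$ and $K>\kappa C_1+1$. The truncation errors are then smaller than the determinant, and all entries are bounded. Cramer's rule gives the result. ∎

*Proof of Proposition 4.4.* Suppose the statement fails. Choose a counterexample $G_\nu$ for each $C=\nu$, and write it as
$$G_\nu=\sum_j\ell_jf_j+\beta\sum_j\ell_j+m',\qquad m'\in\mathbb Z.$$
The integers $m'$ are bounded, since $G_\nu(\alpha_0)\to0$. Pass to a subsequence on which $m'$ and the list of nonzero coefficients are fixed, and each index is either fixed or tends to infinity.

Let $G^{\rm hi}_\nu$ be the sum of the terms $\ell_jf_j$ with unbounded indices. Then $G^{\rm lo}=G_\nu-G_\nu^{\rm hi}$ does not depend on $\nu$. By (4.1), $\partial_\alpha^kf_j(\alpha_0)=O(1/j)$ for every $k$. So every derivative of $G^{\rm lo}$ vanishes at $\alpha_0$, and $G^{\rm lo}\equiv0$ by analyticity.

If there are no unbounded indices, then $G_\nu\equiv0$ with bounded $\langle\ell\rangle$, a contradiction. Otherwise let $A_\nu$ be the smallest unbounded index. Along a further subsequence, each unbounded index is either at most $A_\nu^\kappa$ for a fixed $\kappa$, or exceeds every fixed power of $A_\nu$.

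By Lemma 4.6, the first group has a derivative of order $\le k_0$ of size at least $A_\nu^{-C}$. The second group contributes less than every power of $A_\nu^{-1}$. Since $A_\nu\le\langle\ell\rangle$, this contradicts the choice of $G_\nu$. ∎

### 4.3 Proof of Theorem 4.1

Fix $n$ and a compact parameter interval $\mathcal I$. Let $\mathcal I_C$ be the closed set of $\alpha_0\in\mathcal I$ at which the conclusion of Proposition 4.4 holds with constant $C$. These sets cover the irrational points of $\mathcal I$.

Fix $C$, and let $G=\ell\cdot\omega-m\not\equiv0$ with $|\ell|\le n$. By Lemma 4.2 and (4.5), $\mathcal I_C$ is covered by $O(\langle\ell\rangle^{C'})$ intervals on each of which one derivative of $G$, of order at most $C$, has modulus at least $\frac12C^{-1}\langle\ell\rangle^{-C}$.

If $|G^{(k)}|\ge b$ on an interval and $k\ge1$, then the set $\{|G|<\varepsilon\}$ in that interval has measure at most $C_k(\varepsilon/b)^{1/k}$. If $k=0$ and $\varepsilon\le b$, the set is empty. Therefore
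$$\big|\{\alpha\in\mathcal I_C:\ |G(\alpha)|<\langle\ell\rangle^{-\tau}\}\big|\lesssim\langle\ell\rangle^{C''-\tau/C},$$
with $C''$ independent of $\tau$.

For a given value of $\langle\ell\rangle$, this set is nonempty for at most $O(\langle\ell\rangle^{n+1})$ pairs $(\ell,m)$. For large $\tau$ the measures are summable. By the Borel–Cantelli lemma, almost every $\alpha\in\mathcal I_C$ lies in only finitely many of these sets. After removing the countably many zeros of the functions $G\not\equiv0$, we obtain (3.1) for all such $G$.

If $G\equiv0$, then $\langle\ell\rangle\le C$ by Proposition 4.4, and $m=0$ by Lemma 4.2. This is the second alternative of Definition 3.1.

Taking countably many $C$, $n$ and $\mathcal I$ shows that almost every $\alpha$ is non-resonant. In case (i), the map $\alpha\mapsto\gamma=1+1/\alpha$ preserves null sets. ∎

## References

[BD] M. Berti, J.-M. Delort, *Almost Global Solutions of Capillary-Gravity Water Waves Equations on the Circle*, Springer, 2018.

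[BFG] J. Bernier, E. Faou, B. Grébert, Long time behavior of the solutions of NLW on the $d$-dimensional torus, Forum Math. Sigma 8 (2020).

[BFPT] M. Berti, R. Feola, M. Procesi, S. Terracina, Reducibility of Klein–Gordon equations with maximal order perturbations, arXiv:2402.11377.

[BG] D. Bambusi, B. Grébert, Birkhoff normal form for partial differential equations with tame modulus, Duke Math. J. 135 (2006).

[ChS] A. Chatzikaleas, J. Smulevici, Null coordinates for quasi-periodic $(1+1)$-dimensional wave operators on the circle with applications to reducibility, arXiv:2502.04826.

[CHWY] G.-Q. Chen, L. He, Y. Wang, D. Yuan, Global solutions of the compressible Euler–Poisson equations with large initial data of spherical symmetry, Comm. Pure Appl. Math. 77 (2024).

[CS] D. Coutand, S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary 3-D compressible Euler equations in physical vacuum, arXiv:1003.4721.

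[De] J.-M. Delort, A quasi-linear Birkhoff normal forms method, Astérisque 341 (2012).

[FGJS] J. Fröhlich, S. Gustafson, B. L. G. Jonsson, I. M. Sigal, Solitary wave dynamics in an external potential, Comm. Math. Phys. 250 (2004).

[GL] X. Gu, Z. Lei, Local well-posedness of the three dimensional compressible Euler–Poisson equations with physical vacuum, J. Math. Pures Appl. 105 (2016).

[Ha] R. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. 7 (1982).

[HJ1] M. Hadžić, J. Jang, Nonlinear stability of expanding star solutions in the radially-symmetric mass-critical Euler–Poisson system, arXiv:1605.08083.

[HJ2] M. Hadžić, J. Jang, A class of global solutions to the Euler–Poisson system, arXiv:1712.00124.

[J1] J. Jang, Nonlinear instability theory of Lane–Emden stars, arXiv:1211.2463.

[J2] J. Jang, Time-periodic approximations of the Euler–Poisson system near Lane–Emden stars, Anal. PDE 9 (2016).

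[JM] J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math. 68 (2015).

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1976.

[Ld] H. Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, Comm. Math. Phys. 260 (2005).

[Li] S.-S. Lin, Stability of gaseous stars in spherically symmetric motions, SIAM J. Math. Anal. 28 (1997).

[LS] T. Luo, J. Smoller, Existence and non-linear stability of rotating star solutions of the compressible Euler–Poisson equations, Arch. Ration. Mech. Anal. 191 (2009).

[LTZ] T. Luo, K. Trivisa, H. Zeng, On the free boundary problems of 3-D compressible Euler equations coupled or uncoupled with a nonlinear Poisson equation, arXiv:2311.00954.

[LW] Z. Lin, X. Wu, On the nonlinear instability of nonrotating stars, arXiv:2608.08335.

[LWZ] Z. Lin, Y. Wang, H. Zhu, Nonlinear stability of non-rotating gaseous stars, Math. Ann. (2025).

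[LXZ1] T. Luo, Z. Xin, H. Zeng, Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation, Arch. Ration. Mech. Anal. 213 (2014).

[LXZ2] T. Luo, Z. Xin, H. Zeng, On nonlinear asymptotic stability of the Lane–Emden solutions for the viscous gaseous star problem, Adv. Math. 291 (2016).

[LZ] T. Luo, R. Zhang, Hadamard local well-posedness for compressible liquids with a free surface, arXiv:2609.40163.

[Ma] T. Makino, On spherically symmetric motions of a gaseous star governed by the Euler–Poisson equations, Osaka J. Math. 52 (2015).

[Ol] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[Po] G. Pólya, On the mean-value theorem corresponding to a given linear homogeneous differential equation, Trans. Amer. Math. Soc. 24 (1922).

[Re] G. Rein, Non-linear stability of gaseous stars, Arch. Ration. Mech. Anal. 168 (2003).

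[TY] B. Temple, R. Young, Time-periodic solutions of the compressible Euler equations and the nonlinear theory of sound, arXiv:2406.00200.
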